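\documentclass[12pt]{amsart}

\usepackage{amssymb,amsthm,amsfonts,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}

\title{Retracts of CAT(0) groups need not be CAT(0)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a CAT(0) group with a retract that is not
quasi-isometric to any CAT(0) space.
\end{abstract}
\maketitle

\section{Introduction}

By a CAT(0) group we mean a group with an isometric, proper and
cocompact action on a CAT(0) space. Our reference for the subject is
\cite{BH}. A subgroup $H<G$ is a {\it retract} if some homomorphism
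$G\to H$ restricts to the identity on $H$. This paper answers the
question whether a retract of a CAT(0) group is CAT(0). The answer is
no, and the failure can be seen in the large scale geometry of the
retract.

A subgroup of a CAT(0) group acts on the same space as the whole
group, so the only issue is cocompactness. Alibegovi\'c and Bestvina
\cite{AB} dealt with it for limit groups. They place a limit group
inside a tower, whose locally CAT(0) model is assembled by gluing
tubes, and in the associated covering space they find a compact {\it
core}, which need not be locally convex. Their method also handles
limit groups over coherent right-angled Artin groups \cite{CDK}. Other
subgroups known to be CAT(0) are the finitely presented subgroups of
fundamental groups of non-positively curved 2-complexes
\cite[II.5.27]{BH}, and the vertex groups of splittings whose edge
groups act cocompactly on convex sets \cite{HR}.

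In the opposite direction, the familiar subgroups of CAT(0) groups
that are not CAT(0) are recognized by their finiteness properties
\cite{BB}, their Dehn functions, or their conjugacy problems
\cite[III.$\Gamma$.5]{BH}. None of these tests can detect a retract,
and neither can Gersten's argument with translation lengths
\cite{Ge}. The next proposition records why. For (1), generate $G$ by
generators of $H$ together with elements killed by the retraction.
Statements (2) and (3) pass to retracts by \cite{Al1,Al2}, (4) holds
because elements of $H$ that are conjugate in $G$ are conjugate in
$H$, and (5) holds for every subgroup.

\begin{prop}\label{basic}
Let $H$ be a retract of a CAT(0) group $G$.
\begin{enumerate}
\item[(1)] $H$ is finitely generated and undistorted. In fact it is
  convex in the Cayley graph of a finite generating set of $G$.
\item[(2)] $H$ is of type $F_\infty$.
\item[(3)] $H$ satisfies a quadratic isoperimetric inequality.
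\item[(4)] $H$ has solvable conjugacy problem.
\item[(5)] $H$ acts properly by semisimple isometries on a CAT(0) space.
\end{enumerate}
\end{prop}

Let $F_1=\langle a,a'\rangle$ and $F_2=\langle b,b'\rangle$ be free
groups of rank 2, put $A=F_1\times F_2$, and let $\langle z\rangle$ be
infinite cyclic. Our groups are the HNN extensions
$$H=\langle A,\ t\mid tat^{-1}=ab\rangle,\qquad
G=\langle A\times\langle z\rangle,\ t\mid tat^{-1}=ab\rangle .$$
Killing $z$ retracts $G$ onto $H$.

\begin{thm*}
The group $G$ is the fundamental group of a compact 3-dimensional
locally CAT(0) complex. Its retract $H$ is not quasi-isometric to any
CAT(0) space.
\end{thm*}

We know of no earlier example of a retract of a CAT(0) group that is
not CAT(0). By the result on 2-complexes quoted above, the dimension
cannot be lowered. The quasi-isometric conclusion does not hold for the
best known groups that narrowly miss being CAT(0). Graph manifold groups
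\cite{KL} and mapping class groups \cite{Pe} are quasi-isometric to
CAT(0) spaces, and by \cite{BS} so is the recently announced
hyperbolic group that is not CAT(0) \cite{OA}.

Hruska and Kleiner \cite{HK} record the related question whether a
subgroup with quasiconvex orbits in the CAT(0) metric must be CAT(0);
see also \cite{Sa}. We do not settle that question. Our group $H$ is
quasiconvex for a word metric on $G$, but it cannot be made
quasiconvex in any CAT(0) space (Corollary \ref{cor}).

The argument runs as follows. In Section 2 we show that $G$ is
CAT(0). The group $G=H*_A(A\times\Z)$ is one floor
of a tower over $H$, and gluing a tube, as in \cite{AB}, gives it a locally CAT(0)
model. The tube requires $a$ and $ab$ to have equal length. This is
impossible if $a$ and $b$ are orthogonal, and the new floor supplies a
direction in which to tilt them. The remaining sections show that no
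core, even in a coarse sense, can do without this direction. In
Section 3 we use the tower to prove that the asymptotic cones of $H$
are at most 2-dimensional. In Section 4 we show that in such a cone,
if it is CAT(0), a half-plane cannot branch off a flat along a curve
that zigzags at infinitely many scales. In Section 5 we produce such a
curve by looking where the powers of $a$ are stretched the most.

Several ingredients have precedents. Orthogonality of commuting
factors, in the presence of a group action, is the content of the
splitting theorems \cite[II.6.21]{BH}, \cite{Mo}. Bridson \cite{Br}
and Brady--Crisp \cite{BC} used constraints on lengths and angles to
force a third dimension on CAT(0) models of 2-dimensional groups. The
homological treatment of top-dimensional planes in Section 3 follows
Kleiner \cite{Kl} and Bestvina--Kleiner--Sageev \cite{BKS}. Munro and
Petyt \cite{MP} used branching of top-dimensional flats to rule out
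quasi-isometries to finite-dimensional CAT(0) cube complexes. What is
new here is an obstruction that involves neither a group action nor a
cubical structure on the target.

\section{A tower with one tube}

\begin{definition}\cite{AB}
A {\it core} of a connected locally CAT(0) space is a compact subspace
whose inclusion is a homotopy equivalence and whose own path metric is
locally CAT(0).
\end{definition}

We use the following case of the gluing theorem on which the
construction in \cite{AB} rests.

\begin{prop}\cite[II.11.13]{BH}\label{tube}
Let $V$ be a compact locally CAT(0) space containing two closed local
geodesics of the same length. The space obtained by attaching the two
ends of a flat cylinder isometrically along these curves is locally
CAT(0).
\end{prop}

Let $T_1,T_2$ be the Cayley trees of $F_1,F_2$, with edges of length
1. Define $\chi:A\to\Z$ by
$$\chi(a)=1,\qquad \chi(b)=-1,\qquad \chi(a')=\chi(b')=0.$$
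Let $A\times\langle z\rangle$ act on $\tilde V=T_1\times T_2\times\R$ by
$$(g_1,g_2)z^n\cdot(p_1,p_2,r)=(g_1p_1,\ g_2p_2,\ r+\chi(g_1,g_2)+n).$$
This differs from the product action by an automorphism, so the
quotient $V$ is the product of two roses and a circle.

\begin{thm}\label{G}
$G$ is the fundamental group of a compact 3-dimensional locally CAT(0)
complex $Y$.
\end{thm}

\begin{proof}
The axes of $a$ and $b$, together with $\R$, span a 3-flat in $\tilde
V$. On it $a$ translates by $(1,0,1)$ and $b$ by $(0,1,-1)$, so $ab$
translates by $(1,1,0)$. The lines through the origin in the
directions $(1,0,1)$ and $(1,1,0)$ therefore project to closed local
geodesics of length $\sqrt2$ that represent $a$ and $ab$. Attach a
tube along them to get $Y$. Proposition \ref{tube} and van Kampen's
theorem finish the proof.
\end{proof}

\begin{lemma}\label{undist}
$A$ is undistorted in $H$.
\end{lemma}

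\begin{proof}
Collapsing the two collars of the tube is a 1-Lipschitz retraction of
a neighborhood of $V$ onto $V$, so $V\to Y$ is a local isometry. By
\cite[II.4.14]{BH}, $\tilde V$ embeds isometrically in the universal
cover $\tilde Y$. Hence $A\times\langle z\rangle$ is undistorted in
$G$. So is its direct factor $A$, and therefore $A$ is undistorted in
the intermediate group $H$.
\end{proof}

The recipe of \cite{AB} for a core is to choose a compact piece of the
cover of each vertex space and then add the tubes. The
following complex has this form.

\begin{example}\label{Q}
Extend $\chi|F_1$ and $\chi|F_2$ affinely over the edges of $T_1$ and
$T_2$, and let $\Sigma\subset\tilde V$ be the graph of the sum of these
two functions. It is $A$-invariant and it contains both lines used in
the proof of Theorem \ref{G}. Its image in $V$ is a product of two
roses. Let $Q\subset Y$ be the union of this image and the tube. Then
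$Q$ is a finite 2-complex and $\pi_1(Q)=H$.

The path metric on $Q$ is not locally CAT(0). At a vertex of $\Sigma$
the edges $a$ and $b^{-1}$ make an angle of $\pi/3$, so the cycle
$a,b^{-1},a',b'$ in the link has length $11\pi/6$. If either $a'$ or
$b'$ is omitted, what remains of $\Sigma$ is isometric to the product
of a tree and a line. Proposition \ref{tube} then applies, and one gets
a core for the smaller subgroup. Both $a'$ and $b'$ will accordingly
play a role in Section 5.
\end{example}

Projection along the $\R$-factor is a 2-Lipschitz map $\tilde
V\to\Sigma$. It descends to $V$, and together with the identity on the
tube it gives a retraction $Y\to Q$. Lifting, we obtain a 2-Lipschitz
map
$$\pi:\tilde Y\to\tilde Y$$
that retracts $\tilde Y$ onto an $H$-invariant copy $\tilde Q$ of the
universal cover of $Q$. Fix a point $q_0\in\tilde Q$. The orbit map
$h\mapsto hq_0$ is a quasi-isometric embedding of $H$ in $\tilde Y$,
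by Proposition \ref{basic}(1).

\section{Asymptotic cones}

From now on $D$ is a pseudometric on $H$ for which the identity map to
the word metric is a quasi-isometry. We do not assume that $D$ is
left-invariant. An {\it asymptotic cone} of $(H,D)$ is an ultralimit of
the pointed spaces $(H,D/r_n,g_n)$, where $g_n\in H$ and
$r_n\to\infty$. The second half of the Theorem will follow from the
next statement, which is proved in Section 5.

\begin{thm}\label{main}
Some asymptotic cone of $(H,D)$ is not CAT(0).
\end{thm}

We need two classical facts about the covering dimension of a compact
metric space $K$ \cite[Chapters V and VI]{HW}. First, $\dim K\leq2$ if
$K$ admits continuous maps to 2-complexes with fibers of arbitrarily
small diameter. Second, if $\dim K\leq 2$ then every continuous map
from a closed subset of $K$ to $S^2$ extends over $K$.

\begin{lemma}\label{dim}
Let $Z$ be an asymptotic cone of $(H,D)$. Every compact set $K\subset
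Z$ has dimension at most 2.
\end{lemma}

\begin{proof}
Choose $C\geq1$ so that for all $h,h'\in H$
$$d(hq_0,h'q_0)\leq C(D(h,h')+1),\qquad D(h,h')\leq C(d(hq_0,h'q_0)+1).$$
Given $\epsilon>0$, cover $K$ by open $\epsilon$-balls with centers
$p_1,\dots,p_m$, and let $\psi_1,\dots,\psi_m$ be a subordinate
partition of unity. By the definition of $Z$ there are $r\geq
1/\epsilon$ and $h_1,\dots,h_m\in H$ with
$$|D(h_i,h_j)-r\,d(p_i,p_j)|\leq\epsilon r\quad\text{for all } i,j.$$
Map the $(m-1)$-simplex to the CAT(0) space $\tilde Y$ by sending the
$i$th vertex to $h_iq_0$ and coning off geodesically, one vertex at a
time. Each face lands in the convex hull of the images of its
vertices. Precomposing with $(\psi_1,\dots,\psi_m)$ gives a continuous
map $\Phi:K\to\tilde Y$.

If $\psi_i(p)$ and $\psi_j(p)$ are both positive, then $D(h_i,h_j)\leq
3\epsilon r$, so $d(h_iq_0,h_jq_0)\leq4C\epsilon r$. Balls in $\tilde
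Y$ are convex, so $d(\Phi(p),h_iq_0)\leq 4C\epsilon r$. Since $\pi$
fixes $h_iq_0$, we get $d(\pi\Phi(p),h_iq_0)\leq 8C\epsilon r$.

Now suppose $\pi\Phi(p)=\pi\Phi(p')$, and choose $i,j$ with
$\psi_i(p)>0$ and $\psi_j(p')>0$. Then $D(h_i,h_j)\leq17C^2\epsilon
r$, and hence $d(p,p')\leq 20C^2\epsilon$. Thus $\pi\Phi$ maps $K$ to
the 2-complex $\tilde Q$ with fibers of diameter at most
$20C^2\epsilon$.
\end{proof}

For the rest of this section and in the next, $Z$ is a CAT(0) space
whose compact subsets have dimension at most 2.

\begin{lemma}\label{link}
Let $W\subset Z$ be simply connected, let $p\in W$, and let
$\theta:W\to\R^2$ be continuous with $\theta^{-1}(0)=\{p\}$. Suppose
$\alpha$ is a loop in $W\setminus\{p\}$ and $\theta\alpha$ has nonzero
winding number about $0$. Then every null-homotopy of $\alpha$ in $Z$
passes through $p$. In particular:
\begin{enumerate}
\item[(1)] every convex set that contains $\alpha$ contains $p$;
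\item[(2)] for every $o\in Z$, the point $p$ lies on a geodesic from
  $o$ to a point of $\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fill $\alpha$ by a singular disk with image $K_1\subset W$, and
suppose it also bounds a singular disk whose image $K_2$ misses $p$.
The two disks form a map $\mu:S^2\to K_1\cup K_2$. The compact set
$\theta(K_1\cap K_2)$ misses an open round disk $U$ about $0$.
Compose $\theta|K_1$ with the quotient map $\R^2\to\R^2/(\R^2\setminus
U)=S^2$, and extend by a constant over $K_2$. This gives a continuous
map $\eta:K_1\cup K_2\to S^2$. Up to sign, the degree of $\eta\mu$ is
the winding number of $\theta\alpha$.

Since $Z$ is contractible, $\mu$ extends to a map of the 3-ball. The
image of this map is compact, contains $K_1\cup K_2$, and has
dimension at most 2, so $\eta$ extends over it. Hence $\eta\mu$ has
degree 0, a contradiction. For (1) and (2), contract $\alpha$ along
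geodesics.
\end{proof}

The following extension property is adapted from \cite{BKS}.

\begin{lemma}\label{extend}
Let $P\subset Z$ be the image of a bilipschitz embedding of $\R^2$,
let $p\in P$, and let $o\in Z$ be a point other than $p$. Then $P$
contains a ray issuing from $p$ whose union with $[o,p]$ is a
geodesic.
\end{lemma}

\begin{proof}
Let $L$ be the bilipschitz constant and let $\delta>0$. Apply Lemma
\ref{link}(2) to the image of the round circle of radius $\delta$
centered at the preimage of $p$. We get $p_1\in P$ with $p\in[o,p_1]$
and $\delta/L\leq d(p,p_1)\leq L\delta$. Repeat with $p_1$ in place of
$p$, and so on. The nested segments $[o,p_i]$ form a ray, and the part
of this ray beyond $p$ stays within $L\delta$ of $P$. Closed bounded
subsets of $P$ are compact, so as $\delta\to0$ a subsequence of these
parts converges to the required ray in $P$.
\end{proof}

\section{Branching along a flat}

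Let $\Upsilon$ be the infinite tripod, written as the union of the
line $\R$ and a ray $B$ attached at $0$. Throughout this section
$$f:\Upsilon\times\R\to Z$$
is an $L$-bilipschitz embedding, $L\geq1$, with the following property
for some $\lambda>0$:
\begin{enumerate}
\item[$(*)$] for every $y\in\R$, the curve $x\mapsto f(x,y)$,
  $x\in\R$, is a geodesic line traversed with speed $\lambda$.
\end{enumerate}

\begin{lemma}\label{flat}
The set $\Pi=f(\R\times\R)$ is a flat plane. It has Euclidean
coordinates in which
$$f(x,y)=(\lambda x+s(y),\ v(y)),$$
where $s$ is $L$-Lipschitz and $v$ is increasing and $L$-bilipschitz.
\end{lemma}

\begin{proof}
The lines in $(*)$ are parallel. By \cite[II.2.14]{BH} they lie in a
convex set that splits as $\R\times N$, and there $f(x,y)=(\lambda
x+s(y),g(y))$. Both $s$ and $g$ are $L$-Lipschitz. Moreover
$d(g(y),g(y'))$ is the distance between two of the lines, so it is at
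least $|y-y'|/L$. It remains to show that $g(y)\in[g(y_1),g(y_2)]$
whenever $y_1<y<y_2$.

Put $o=f(0,y_1)$ and $p=f(0,y)$. Apply Lemma \ref{link}(2) to the
image of the boundary of $[-R,R]\times[y_1,y_2]$. We get a point
$q=f(x',y')$ on this loop with $p\in[o,q]$. Projecting to $N$, we see
that $g(y)\in[g(y_1),g(y')]$ and
$$0<d(g(y_1),g(y))=\frac{d(o,p)}{d(o,q)}\,d(g(y_1),g(y')).$$
So $y'\neq y_1$. If $|x'|=R$ then $d(o,q)\geq R/L$, which is
impossible for large $R$. Hence $y'=y_2$.
\end{proof}

The half-plane $f(B\times\R)$ meets $\Pi$ along the curve $y\mapsto
(s(y),v(y))$. We now restrict the shape of this curve.

\begin{definition}
A function $s:\R\to\R$ {\it has deep valleys} if there are $\kappa>0$
and an infinite sequence $y_1<y_2<\cdots$ such that for all $j<k$ some
$y\in(y_j,y_k)$ satisfies
$$s(y)\leq\min\{s(y_j),s(y_k)\}-\kappa(y_k-y_j).$$
\end{definition}

\begin{thm}\label{valleys}
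The function $s$ of Lemma \ref{flat} does not have deep valleys.
\end{thm}

\begin{proof}
Suppose it does. Let $P$ be the image of $((-\infty,0]\cup
B)\times\R$. This is a bilipschitz plane, and it contains the part of
$\Pi$ to the left of the branching curve. Local geodesics in $Z$ are
geodesics, so Lemma \ref{extend} gives, for each $k$, a unit speed
geodesic line $\ell_k:\R\to P$ with
$$\ell_k(u)=(u,v(y_k))\in\Pi\qquad\text{for } u\leq s(y_k).$$
If $(u',v')\in\Pi$, then its distance to $\ell_k(u'')$ is
$u'-u''+o(1)$ as $u''\to-\infty$. The triangle inequality therefore
gives
\begin{equation}\label{bus}
d\big((u',v'),\ell_k(u)\big)\geq u-u'\qquad\text{for all } u\in\R.
\end{equation}
The function $u\mapsto d(\ell_j(u),\ell_k(u))$ is convex. Let $e_{jk}$
be its limiting slope as $u\to+\infty$.

{\bf Claim.} For every $\epsilon>0$ there are $j<k$ with
$e_{jk}\leq\epsilon$.

Otherwise, for any $n$ and all large $u$, the points
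$\ell_1(u),\dots,\ell_n(u)$ are more than $\epsilon u$ apart and lie
within $2u$ of $f(0,y_1)$. They lie in the $L$-bilipschitz plane $P$,
so $n$ is bounded in terms of $\epsilon$ and $L$. This proves the
claim.

Fix $M>\max\{2L^2,\,5L/(2\kappa)\}$ and choose $j<k$ with $e_{jk}\leq
1/M$. Put
$$u_0=\min\{s(y_j),s(y_k)\},\qquad w=v(y_k)-v(y_j),\qquad R=Mw,$$
and consider the four points
$$q=\ell_j(u_0),\quad q'=\ell_k(u_0),\quad o=\ell_j(u_0+R),\quad
o'=\ell_k(u_0+R).$$
Then $q,q'\in\Pi$ and $d(q,q')=w$. By convexity, $d(o,o')\leq
w+e_{jk}R\leq2w$. In a CAT(0) quadrilateral the sum of the squares of
the diagonals is at most the sum of the squares of the sides; this
follows from the 4-point condition \cite[II.1.11]{BH}. Hence
$$d(q',o)^2+d(q,o')^2\leq 2R^2+5w^2.$$
By \eqref{bus}, $d(q,o')\geq R$. It follows that $d(q',o)^2\leq
R^2+5w^2$, so $d(q',o)\leq R+5w/(2M)$.

Let $E$ be the closed ball of radius $R+5w/(2M)$ about $o$. It is
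convex and contains $q$, $q'$ and $o'$. The image under $f$ of a
straight segment joins $o'$ to $o$ by a path $\beta\subset P$ that
stays within $2L^2w\leq R$ of $o$. So $E$ contains the loop
$$\alpha=[q,q']\cdot[q',o']\cdot\beta\cdot[o,q].$$
The first side of $\alpha$ lies in $\Pi$ and the other three lie in
$P$.

Choose $y\in(y_j,y_k)$ as in the definition of deep valleys, and let
$p=f(0,y)$. Since $w\leq L(y_k-y_j)$, we have $s(y)\leq u_0-\kappa
w/L$. By \eqref{bus},
$$d(p,o)\geq R+\kappa w/L>R+5w/(2M).$$
Thus $p\notin E$, and in particular $\alpha$ misses $p$.

Finally, let $W=f(\Upsilon\times\R)$ and define $\theta:W\to\R^2$ by
$$\theta(f(x,y'))=(\bar x,\ y'-y),$$
where $\bar x=x$ for $x\in\R$ and $\bar x=-d(0,x)$ for $x\in B$. Then
$\theta^{-1}(0)=\{p\}$, and $\theta(P)$ is the closed left half-plane.
The image of $[q,q']$ is the curve
$$y'\mapsto\big((u_0-s(y'))/\lambda,\ y'-y\big),\qquad y_j\leq y'\leq y_k.$$
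It crosses the horizontal axis exactly once, and does so to the right
of the origin. The rest of $\theta\alpha$ lies in the closed left
half-plane and misses the origin. So $\theta\alpha$ has winding number
$\pm1$, and Lemma \ref{link}(1) gives $p\in E$. This is a
contradiction.
\end{proof}

\section{Lines of maximal stretch}

We return to the pseudometric $D$ on $H$. For $g\in H$ set
$$\|g\|=\sup_{h\in H}D(h,hg).$$
This is finite, symmetric and subadditive. Therefore
$$\lambda=\lim_{m\to\infty}\frac{\|a^m\|}{m}=\inf_{m\geq1}\frac{\|a^m\|}{m}$$
exists, and $\lambda>0$ by Lemma \ref{undist}. The relation
$(ab)^m=ta^mt^{-1}$ gives
\begin{equation}\label{ab}
\lim_{m\to\infty}\frac{\|(ab)^m\|}{m}=\lambda .
\end{equation}
Put $\Delta(m)=\max_{0\leq j\leq m}(\|a^j\|-\lambda j)$, so that
$\Delta(m)/m\to0$.

An averaging argument finds a place where finitely many parallel
segments are all stretched almost maximally.

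\begin{lemma}\label{avg}
For every finite set $S\subset F_2$ and every $m\geq1$ there is $g\in
H$ such that
$$D(gw,ga^mw)\geq\lambda m-|S|\Delta(m)-1\qquad\text{for all } w\in S.$$
\end{lemma}

\begin{proof}
Let $N$ be large and choose $h$ with $D(h,ha^{Nm})\geq\lambda Nm-1$.
For $w\in S$ and $0\leq i<N$ set
$$\delta_{i,w}=\|a^m\|-D(ha^{im}w,\ ha^{(i+1)m}w).$$
Since $w$ commutes with $a$, we have $\delta_{i,w}\geq0$. The triangle
inequality gives $D(hw,ha^{Nm}w)\geq\lambda Nm-1-2\|w\|$, and hence
$$\sum_{i}\delta_{i,w}\leq N\Delta(m)+1+2\|w\|.$$
Sum over $w$ and average over $i$. If $N$ is large enough, some $i$
satisfies $\sum_w\delta_{i,w}\leq|S|\Delta(m)+1$. As
$\|a^m\|\geq\lambda m$, the element $g=ha^{im}$ works.
\end{proof}

We next describe a copy of $\Upsilon\times\R$ inside $A$ at each
scale. Set $y_0=0$ and choose positive integers $n_k$ inductively so
that
$$n_k\geq k\,y_{k-1},\qquad y_k=y_{k-1}+2n_k.$$
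Let $I_k^+=(y_{k-1},\,y_{k-1}+n_k)$ and $I_k^-=(y_{k-1}+n_k,\,y_k)$ be
the two halves of $(y_{k-1},y_k)$. For a positive integer $r$, let
$\gamma_r$ be the unit speed geodesic line in $T_2$ which has
$\gamma_r(-i)=(b')^{-i}$ for $i\geq0$ and whose positive half spells
$$b^{rn_1}\,b'\,b^{-rn_1}\,b'\,b^{rn_2}\,b'\,b^{-rn_2}\,b'\cdots.$$
For $y\in\R$ put $y^{(r)}=\gamma_r(\lfloor ry\rfloor)\in F_2$. For
$x\in\Upsilon$ define $x^{[r]}\in F_1$ by $x^{[r]}=a^{\lfloor
rx\rfloor}$ if $x\in\R$, and $x^{[r]}=(a')^{\lfloor r\,d(0,x)\rfloor}$
if $x\in B$.

\begin{lemma}\label{limit}
There are an asymptotic cone $Z$ of $(H,D)$ and a bilipschitz
embedding $f:\Upsilon\times\R\to Z$ that satisfies $(*)$ and has the
following property. If $\tau>0$ and $y,\,y+\tau\in I_k^{\pm}$, then
\begin{equation}\label{diag}
d\big(f(0,y),\ f(\pm\tau,y+\tau)\big)\leq\lambda\tau,
\end{equation}
with the same sign in both places.
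\end{lemma}

\begin{proof}
For each $n$ choose an integer $r_n\geq n$ so large that
$$(2n^2+1)\Delta(2nr_n)+1\leq r_n/n.$$
Let $S_n=\{y^{(r_n)}: y\in\frac1n\Z,\ |y|\leq n\}$. This set has at
most $2n^2+1$ elements. Apply Lemma \ref{avg} to $S_n$ with $m=2nr_n$,
and let $g_n=ga^{nr_n}$ for the resulting $g$. Then
\begin{equation}\label{long}
D(g_na^{-nr_n}w,\ g_na^{nr_n}w)\geq2\lambda nr_n-r_n/n
\qquad\text{for all } w\in S_n.
\end{equation}
Let $Z$ be the cone with scales $r_n$ and basepoints $g_n$, for any
nonprincipal ultrafilter. Let $f(x,y)$ be the point represented by the
sequence $g_n\,x^{[r_n]}\,y^{(r_n)}$. The word distance in $A$ between
the elements attached to $(x,y)$ and $(x',y')$ is
$r_n(d(x,x')+|y-y'|)+O(1)$. By Lemma \ref{undist}, $f$ is a
bilipschitz embedding.

To verify $(*)$, fix $y$ and real numbers $x<x'$. The definition of
$\lambda$ gives $d(f(x,y),f(x',y))\leq\lambda(x'-x)$. For the reverse
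inequality, take $n$ large and choose $w\in S_n$ within word distance
$r_n/n+1$ of $y^{(r_n)}$. Replacing $y^{(r_n)}$ by $w$ does not change
the limit points. Write $i=\lfloor r_nx\rfloor$ and $i'=\lfloor
r_nx'\rfloor$. By \eqref{long},
\begin{align*}
D(g_na^iw,\ g_na^{i'}w)
&\geq 2\lambda nr_n-r_n/n-\|a^{nr_n+i}\|-\|a^{nr_n-i'}\|\\
&\geq\lambda(i'-i)-3r_n/n.
\end{align*}
Dividing by $r_n$ and passing to the limit proves $(*)$.

Now let $y,\,y+\tau\in I_k^\pm$. For large $n$ we have
$(y+\tau)^{(r_n)}=y^{(r_n)}b^{\pm m_n}$, where $|m_n-r_n\tau|\leq1$.
So $f(\pm\tau,y+\tau)$ is represented by $g_ny^{(r_n)}(ab)^{\pm m_n}$,
while $f(0,y)$ is represented by $g_ny^{(r_n)}$. Inequality
\eqref{diag} follows from \eqref{ab}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $Z$ and $f$ from Lemma \ref{limit}, and let $L\geq 1$ be a
bilipschitz constant for $f$. Suppose that $Z$ is CAT(0). By Lemma
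\ref{dim}, the results of Section 4 apply. Let $s$ and $v$ be the
functions of Lemma \ref{flat}. For $y,\,y+\tau\in I_k^\pm$ with
$\tau>0$, inequality \eqref{diag} reads
$$\big(\pm\lambda\tau+s(y+\tau)-s(y)\big)^2+\big(v(y+\tau)-v(y)\big)^2
\leq\lambda^2\tau^2.$$
The second square is at least $\tau^2/L^2$. Expanding the first, we
obtain
$$\pm\big(s(y+\tau)-s(y)\big)\leq-\sigma\tau,\qquad\text{where }
\sigma=\frac1{2\lambda L^2}.$$
By continuity, $s$ falls by at least $\sigma n_k$ across $I_k^+$ and
rises by at least $\sigma n_k$ across $I_k^-$.

Let $j<k$ with $k\geq2L/\sigma$, and put $y=y_{k-1}+n_k\in(y_j,y_k)$.
Then $s(y)\leq s(y_k)-\sigma n_k$. Since $s$ is $L$-Lipschitz and
$y_{k-1}\leq n_k/k$, we also have
$$s(y)\leq s(y_{k-1})-\sigma n_k\leq s(y_j)+Ly_{k-1}-\sigma n_k
\leq s(y_j)-\sigma n_k/2.$$
Finally, $y_k-y_j\leq3n_k$. So a tail of the sequence $(y_k)$ shows
that $s$ has deep valleys, with $\kappa=\sigma/6$. This contradicts
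Theorem \ref{valleys}.
\end{proof}

Recall that a subset of a CAT(0) space is {\it quasiconvex} if all
geodesics between its points stay in a fixed neighborhood of it. The
next corollary and Theorem \ref{G} together give the Theorem of the
introduction.

\begin{cor}\label{cor}
There is no quasi-isometric embedding of $H$ into a CAT(0) space with
quasiconvex image. In particular, $H$ is not quasi-isometric to a
CAT(0) space, and no group quasi-isometric to $H$ is CAT(0).
\end{cor}

\begin{proof}
Suppose $\varphi:H\to X$ is such an embedding, and let
$D(h,h')=d(\varphi(h),\varphi(h'))$. Every asymptotic cone $Z$ of
$(H,D)$ sits isometrically in an asymptotic cone of $X$, which is
CAT(0) \cite[II.3.10]{BH}. Geodesics in the latter are limits of
geodesics in $X$, so quasiconvexity of $\varphi(H)$ makes $Z$ convex.
Hence $Z$ is CAT(0), contrary to Theorem \ref{main}. The image of a
quasi-isometry is coarsely dense, and therefore quasiconvex.
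\end{proof}

\begin{remark}
The covering space of $Y$ associated to $H$ has no core, although $Y$
retracts onto the finite complex $Q$ of Example \ref{Q}. The splitting
$G=H*_A(A\times\Z)$ also shows the limits of the Convex Splitting
Theorem of \cite{HR}. Its edge group is CAT(0) and undistorted, but
one of its vertex groups is not CAT(0). So convexity of the edge
groups cannot be weakened to these two conditions.
\end{remark}

\end{document}
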